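\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Def}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bulk}{\mathbb A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Mult}{\operatorname{Mult}}

\title[Non-Hermitian random matrices with a band variance profile]{Non-Hermitian random matrices with a band variance profile: The localization transition and Poisson statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y_n$ be an $n\times n$ block tridiagonal matrix with blocks of size $W$, independent complex Gaussian entries and a doubly stochastic variance profile. Its eigenvalues follow the circular law as soon as $W\to\infty$. We prove that its eigenvectors undergo a localization transition at $W\asymp\sqrt n$, and we find their limiting law on both sides of the transition and in the critical window. The profile of an eigenvector with eigenvalue $z$ is the exponential of a Brownian motion with drift, on the length scale $2p(1-|z|^2)W^2$, where $p$ is the variance that a row places in each neighboring block. For $W=o(\sqrt n/\log n)$ we also prove that the local eigenvalue statistics in the bulk are Poisson. The main step is an exact formula for the law of an eigenvector, which leads to a transfer operator with a spectral gap uniform in $W$.
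\end{abstract}

\maketitle

\section{Introduction}

The \emph{empirical spectral distribution} (ESD) $\mu_M$ of an $n\times n$ matrix $M$ gives mass $1/n$ to each eigenvalue. When the entries are independent, one wants to know how the spectrum depends on their variances. Cook, Hachem, Najim and Renfrew \cite{CHNR} answered this at the global scale for a large class of profiles with variances $O(1/n)$, in terms of a system of Master Equations. The following case of their work is used below.

\begin{theo}[{\cite[Theorem 2.4]{CHNR}}]\label{thm:CHNR}
Let $Y_n=n^{-1/2}(\sigma_{ij}X_{ij})$, where the $X_{ij}$ are i.i.d., centered, of unit variance and with a finite moment of order greater than $4$. Suppose that the $\sigma_{ij}$ are uniformly bounded and that $(\sigma_{ij}^2/n)$ is doubly stochastic. Then $\mu_{Y_n}$ converges weakly in probability to the uniform law on the unit disk.
\end{theo}

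The same paper proposes band matrices of width $W=o(n)$ as the next case to study. Their global law is now well understood \cite{JJLO,Tik,Han1,Han2}. Han and Song \cite{HS} obtained the circular law for every doubly stochastic profile whose largest entry tends to zero, under a regularity condition on the entries. The ESD therefore does not detect the geometry of the profile. The geometry should instead govern the eigenvectors and the local eigenvalue statistics.

For Hermitian band matrices the prediction is classical \cite{CMI,FM1}. Eigenvectors should be localized on $W^2$ sites, so that a transition occurs at $W\asymp\sqrt n$, with Poisson statistics below it. After \cite{Sch,PSSS,CS,CPSS}, Drogin \cite{Dro} proved localization for $W\ll\sqrt n$. Yau and Yin \cite{YY} and Erd\H os and Riabov \cite{ER} proved delocalization for $W\ge n^{1/2+\varepsilon}$. Fyodorov and Mirlin \cite{FM2} computed eigenvector statistics across the transition by non-rigorous methods.

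Much less is known without symmetry. The closest result is that of M.~and T.~Shcherbina \cite{SS2}, who showed that the second correlation function of characteristic polynomials changes behavior at $W\asymp\sqrt n$. The localized regime is described in \cite{Han1} as almost unexplored. The Hermitian arguments do not carry over. They begin with an a priori bound on the off-diagonal entries of the resolvent, and for a non-Hermitian matrix these entries can grow exponentially with the distance \cite{HN}. Spectral averaging also fails to give sharp Wegner and Minami estimates, because the eigenvalues are badly conditioned.

In this article we establish the transition for the complex Gaussian block band model. We obtain the localization length with its exact constant, the limiting law of an eigenvector for every ratio of $W^2$ to $n$, and Poisson statistics up to a logarithmic factor from the threshold. The limiting shape is the one that Rifkind and Vir\'ag \cite{RV} found for critical one-dimensional Schr\"odinger operators. To our knowledge, eigenvectors in the critical window had not been identified rigorously for any band matrix model, Hermitian or not.

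\subsection{The model}

\begin{Def}[Block band matrix]\label{def:model}
Fix $p\in(0,1/2)$. Let $m\ge2$, $W\ge1$ and $n=mW$. Let $S$ be the $m\times m$ tridiagonal matrix with
\[
S_{a,a\pm1}=p,\qquad S_{aa}=1-2p\quad(1<a<m),\qquad S_{11}=S_{mm}=1-p .
\]
The matrix $Y=Y_n$ consists of $m^2$ blocks $Y_{ab}$ of size $W\times W$. Its entries are independent centered circular complex Gaussian variables, and those of $Y_{ab}$ have variance $S_{ab}/W$.
\end{Def}

The variance profile is doubly stochastic. Since $Y^{\mathsf T}$ has the same law as $Y$, the statements below about right eigenvectors also hold for left eigenvectors.

\subsection{Eigenvector profiles and the localization length}

Split an eigenvector into blocks, $\psi=(\psi_1,\dots,\psi_m)$ with $\psi_a\in\C^W$, and set $t_a=\log|\psi_a|^2$. We call $(t_a)$, taken up to an additive constant, its \emph{profile}. The mean eigenvalue density $\rho_n$ and the law $\PP_z$ of an eigenvector with eigenvalue $z$ are defined by
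\[
\E\sum_{\lambda}\Phi(\lambda,\psi^\lambda,Y)=\int_\C\rho_n(z)\,\E_z[\Phi(z,\psi,Y)]\,dz .
\]
Here $\lambda$ runs over the eigenvalues, and $\Phi\ge0$ does not depend on the normalization of the eigenvector $\psi^\lambda$. Lemma \ref{lem:KR} provides versions of $\rho_n(z)$ and $\PP_z$ for every $z$ under consideration. The localization length, measured in blocks, will be
\begin{equation}\label{eq:xi}
\xi=\xi(z)=2p\,(1-|z|^2)\,W .
\end{equation}
This corresponds to $2p(1-|z|^2)W^2$ coordinates. The size of the system in these units is $m/\xi\asymp n/W^2$.

\section{Presentation of the results}

\subsection{Notational preliminaries}

Fix $\varepsilon\in(0,1/2)$ and let $\bulk=\{z:\varepsilon\le|z|\le1-\varepsilon\}$. The constants $C,c,W_0>0$ and $q\in(0,1)$ depend only on $p$ and $\varepsilon$, and may change from line to line. The symbol $o(1)$ refers to $W\to\infty$ and is uniform in $z\in\bulk$. We write
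\[
r=|z|,\qquad u=1-r^2,\qquad \chi(w)=\det(w-Y).
\]
We use $(N)_k=N(N-1)\cdots(N-k+1)$ and $f^\pm=\max(\pm f,0)$. The submatrix of $M$ with rows $I$ and columns $I'$ is $M_{I,I'}$. The blocks $1,\dots,m$ are viewed as the vertices of a path, whose edge $e$ joins $e$ to $e+1$.

\subsection{Statement of the results}

The first result says that, in the mean, the circular law holds without any averaging in $z$.

\begin{theo}[Density]\label{thm:density}
We have $\rho_n(z)=(1+o(1))\,n/\pi$, uniformly in $m\ge2$ and $z\in\bulk$.
\end{theo}

Let $B$ be a two-sided standard Brownian motion.

\begin{theo}[Main result]\label{thm:shape}
Let $z\in\bulk$, $W\to\infty$ and $m/\xi\to T\in[0,\infty]$. Under $\PP_z$, the directions $\psi_a/|\psi_a|$ are, up to a common phase, independent, uniform on the sphere and independent of the profile. The profile behaves as follows.
\begin{enumerate}
\item If $T=0$, then $\max_a|t_a-t_1|\to0$ in probability.
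\item If $0<T<\infty$, let $U$ be uniform on $[0,T]$ and independent of $B$, and put $\mathcal Y(v)=B(v)-|v-U|/2$. Then, in law for the uniform topology,
\[
\big(t_{1\vee\lceil mv\rceil}-t_1\big)_{v\in[0,1]}\ \longrightarrow\ \big(\mathcal Y(Tv)-\mathcal Y(0)\big)_{v\in[0,1]} .
\]
\item If $T=\infty$, let $J$ maximize $t_a$ and let $v_*$ maximize $\mathcal Y(v)=B(v)-|v|/2$. Then $J/m$ is asymptotically uniform on $[0,1]$. Independently of it, in law for the locally uniform topology,
\[
\big(t_{J+\lfloor\xi v\rfloor}-t_J\big)_{v\in\R}\ \longrightarrow\ \big(\mathcal Y(v_*+v)-\mathcal Y(v_*)\big)_{v\in\R}.
\]
\end{enumerate}
\end{theo}

The next theorem concerns all bulk eigenvectors at once. Its first part allows $W$ to stay fixed.

\begin{theo}[Localization and delocalization]\label{thm:all}
Normalize the eigenvectors to have unit length.
\begin{enumerate}
\item For every $D>0$ there is $A=A(D,p,\varepsilon)$ such that the following holds for all $W\ge W_0$ and $m\ge2$, with probability at least $1-n^{-D}$. Every eigenvalue $\lambda\in\bulk$ has a center $J_\lambda$ with
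\[
|\psi^\lambda_a|^2\le n^A\exp\Big(-\frac{|a-J_\lambda|}{10\,\xi(\lambda)}\Big),\qquad 1\le a\le m .
\]
\item If $W^2/(n\log n)\to\infty$, then $\max_{\lambda\in\bulk}\max_a\big|\,m|\psi_a^\lambda|^2-1\big|\to0$ in probability.
\end{enumerate}
\end{theo}

\begin{theo}[Poisson statistics]\label{thm:poisson}
Fix $z$ with $0<|z|<1$. If $W\to\infty$ and $W\log n=o(\sqrt n)$, then $\sum_\lambda\delta_{\sqrt n(\lambda-z)}$ converges in law to the Poisson process on $\C$ with intensity $1/\pi$.
\end{theo}

\begin{rem}
By Theorem \ref{thm:density}, an eigenvalue chosen uniformly at random is asymptotically uniform in the disk. Since $\varepsilon$ is arbitrary, Theorem \ref{thm:shape} also gives the limiting law of a uniformly chosen eigenvector. The factor $1-|z|^2$ in \eqref{eq:xi} is the mass that the Master Equations of \cite{CHNR} place outside the circle through $z$.
\end{rem}

\subsection{Outline of the proof}

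\subsubsection*{1. An exact formula} Section \ref{sec:exact} starts from the Kac--Rice formula for eigenvalue--eigenvector pairs. This use of the formula goes back to \cite{EKS}; see also \cite{Fyo}. It weights a profile by an explicit factor and by a conditional expectation of $|\chi'(z)|^2$. Conditioning on the eigenvector preserves the independence of the rows, and this lets us compute the expectation. The result is a sum over rooted forests and integer flows on the path. A similar combination of a gradient field and spanning trees appears in the hyperbolic sigma model \cite{DS}.

\subsubsection*{2. The transfer operator} Section \ref{sec:transfer} rewrites the sum as a power of an integral operator. Transfer operators were applied to band matrices in \cite{SS1,SS2}. Ours is positive on its dominant part, and its rescaled limit has a spectral gap. All estimates are therefore uniform in $m$. Two exact identities determine its top eigenvalue and the drift of the profile.

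\subsubsection*{3. Eigenvectors} Section \ref{sec:vectors} deduces Theorems \ref{thm:density}--\ref{thm:all}, using the spectral method for limit theorems of Markov chains.

\subsubsection*{4. Eigenvalues} Section \ref{sec:poisson} follows the strategy of Molchanov and Minami \cite{Mol,Min}, which is to cut the system into independent boxes. Our substitute for Minami's estimate comes from the exact formula, evaluated at a point close to $z$. The cutting is done on log-determinants, so no perturbation theory for non-normal eigenvalues is needed.

\subsection{Open questions}

The proof uses the Gaussian law and the block structure. Real or non-Gaussian entries, other band profiles, and neighborhoods of the origin and of the unit circle are not covered. We do not identify the local eigenvalue statistics when $W\gtrsim\sqrt n/\log n$. The logarithm in Theorem \ref{thm:poisson} should be removable.

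\section{An exact formula for the law of an eigenvector}\label{sec:exact}

Given a profile $t$, set $x_a=e^{t_a}$, $\eta_e=t_{e+1}-t_e$ and
\[
s_a=(Sx)_a,\qquad y_a=\frac{x_a}{s_a},\qquad p_a^\pm=\frac{S_{a,a\pm1}\,x_{a\pm1}}{s_a},\qquad
\mathcal A(\eta)=\sum_{a=1}^m\big(-\log y_a+r^2(y_a-1)\big),
\]
with $p_1^-=p_m^+=0$. Put $\gamma=W^We^{-Wr^2}/(W-1)!$. Let $\E^{z,\eta}$ denote expectation given $Y\psi=z\psi$, where $\psi_a$ is $\sqrt{x_a}$ times the first basis vector of $\C^W$.

\subsection{The Kac--Rice formula}

\begin{lemma}\label{lem:KR}
If $\Phi\ge0$ is a function of $\eta$ and of the spectrum of $Y$, then
\begin{equation}\label{eq:KR}
\rho_n(z)\,\E_z[\Phi]=\frac1\pi\int_{\R^{m-1}}\gamma^me^{-W\mathcal A(\eta)}\,\E^{z,\eta}\big[|\chi'(z)|^2\Phi\big]\,d\eta .
\end{equation}
The directions of the blocks are distributed as stated in Theorem \ref{thm:shape}.
\end{lemma}

\begin{proof}
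Almost surely the eigenvalues are simple and no eigenvector has a zero coordinate. Indeed, the exceptional matrices form an algebraic set. This set does not contain a tridiagonal matrix with distinct diagonal entries and small nonzero off-diagonal entries.

We apply the Kac--Rice formula \cite[Chapter 6]{AW} to $(z,\psi)\mapsto(z-Y)\psi$, in the chart where the first coordinate of $\psi$ equals $1$. At a zero, the adjugate of $z-Y$ has range $\C\psi$ and trace $\chi'(z)$. Hence the complex Jacobian is $\pm\chi'(z)$. The Gaussian vector $(z-Y)\psi$ has density
\[
\prod_a\Big(\frac W{\pi s_a}\Big)^We^{-Wr^2y_a}
\]
at the origin. The law of $Y$ is invariant under conjugation by block-diagonal unitary matrices. So the integrand depends on $\psi$ only through $x$, which gives the statement about directions. In polar coordinates, block $a$ contributes $\pi^Wx_a^W\,dt_a/(W-1)!$. Passing to the chart removes one of the variables $t_a$ and a factor $\pi$.
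\end{proof}

\subsection{Expansion of the determinant}

A \emph{configuration} $I$ consists of the following data:
\begin{itemize}
\item a partition of $\{1,\dots,m\}$ into intervals;
\item one vertex in each interval, called its \emph{root};
\item for each edge inside an interval, one of its two endpoints, called its \emph{owner}.
\end{itemize}
An edge has class $\mathsf L$ if it lies in an interval to the left of the root, and class $\mathsf R$ if it lies to the right of the root. An edge between two intervals has class $\mathsf C$. Put $\sgn I=(-1)^{\#\{\text{edges of class }\mathsf L\}}$.

Consider the ordered triple (edge $a-1$, vertex $a$, edge $a$). Let $I_a$ be the subset formed by the edges that $a$ owns, together with the vertex $a$ if it is a root. Let $n_a=|I_a|$, so that $\sum_an_a=m$. The \emph{flux} through an edge is
\[
f_e=\sum_{a\le e}(1-n_a),\qquad f_0=f_m=0 .
\]
An edge of class $\mathsf L$ has flux $0$ if its owner is its left endpoint, and flux $1$ otherwise. An edge of class $\mathsf R$ has flux $0$ if its owner is its right endpoint, and flux $-1$ otherwise. An edge of class $\mathsf C$ has flux $0$. So the classes and the fluxes determine $I$.

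For $w\in\C$ put $\delta=w-z$. Define a matrix and a vector, both indexed by the triple above:
\[
C_a=\begin{pmatrix}p_a^-(1-p_a^-)&0&p_a^-p_a^+\\0&0&0\\p_a^-p_a^+&0&p_a^+(1-p_a^+)\end{pmatrix},\qquad
v_a=\begin{pmatrix}zp_a^-\\ \delta\\-zp_a^+\end{pmatrix}.
\]
For two configurations $I,I'$ with the same fluxes, let
\[
D_a^0=\det(C_a)_{I_a,I'_a},\qquad D_a^1=\det(C_a+v_av_a^*)_{I_a,I_a'}-D_a^0 .
\]
Finally, let $\Mult_a(N;i,i')$ be the probability that $N$ independent draws from row $a$ of $S$ give $a-1$ exactly $i$ times and $a+1$ exactly $i'$ times. It is zero if $N<0$.

\begin{prop}\label{prop:exact}
We have
\begin{equation}\label{eq:exact}
\gamma^m\,\E^{z,\eta}|\chi(w)|^2=W^m\sum_{I,I'}\sgn I\,\sgn I'\;e^{\sum_ef_e\eta_e}\sum_{k_1,\dots,k_{m-1}\ge0}\ \prod_{a=1}^mQ_a .
\end{equation}
The outer sum is over pairs of configurations with the same fluxes, $k_0=k_m=0$, and
\begin{equation}\label{eq:Q}
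Q_a=\sum_{j\ge0}e^{-Wr^2}\frac{(W|w|^2)^j}{j!}\,\Mult_a\big(W-j-n_a;\,k_{a-1}+f_{a-1}^-,\,k_a+f_a^+\big)\sum_{h=0}^{1\wedge n_a}\frac{(W-j-h)_{n_a-h}}{(Wy_a)^{n_a-h}}\,D_a^h .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the conditioned rows.} Call the coordinates $(a,1)$ \emph{special} and the others \emph{ordinary}. The conditioning reads
\[
\sum_bY_{(a,i),(b,1)}\sqrt{x_b}=z\sqrt{x_a}\,1_{\{i=1\}} .
\]
It acts on each row separately and involves only the special columns. In $w-Y$, multiply column $(b,1)$ by $\sqrt{x_b}$ and divide row $(a,1)$ by $\sqrt{x_a}$, for all $a$ and $b$. This does not change the determinant.

View the special part of a row as a linear form in $\phi\in\C^m$, and put $d_e=\phi_{e+1}-\phi_e$. For a row of block $a$, we write this form in the variables $(d_{a-1},\phi_a,d_a)$. Gaussian conditioning gives independent rows with the following structure.
\begin{itemize}
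\item For $i\ge2$, the mean of row $(a,i)$ is $w$ times the basis vector $(a,i)$. Its centered part has ordinary entries of variance $S_{ab}/W$, and a special part with covariance $(s_a/W)C_a$. All these are independent.
\item The mean of row $(a,1)$ is the special form $w\phi_a-z\sum_bS_{ab}x_b\phi_b/s_a$, whose coefficient vector is $v_a$. Its centered part has the law described above, divided by $\sqrt{x_a}$.
\end{itemize}

\emph{Step 2: forests.} Consider the matrix of the map $\phi\mapsto(\phi_1,d_1,\phi_2,\dots,d_{m-1},\phi_m)$. An $m\times m$ minor of it vanishes unless the chosen edges form intervals that cover the path and contain exactly one chosen vertex each. In that case it equals $(-1)^{\#\{\text{edges of class }\mathsf L\}}$. By the Cauchy--Binet formula, $\chi(w)$ is the corresponding signed sum of determinants in which the special columns are replaced by the chosen edge and vertex columns. In such a determinant, an edge column can only be matched with a row of one of its endpoints, which we call its owner.

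\emph{Step 3: the expectation.} The quantity $|\chi(w)|^2$ is a Hermitian form in each row. Its expectation is thus a sum over the ways of replacing each row either by its mean or by its centered part. Suppose that in block $a$ we take the mean for $j=j_a$ ordinary rows, and for $h=h_a\in\{0,1\}$ special rows. The ordinary ones contribute $\binom{W-1}{j}|w|^{2j}$ and remove their own columns. There remain $W-j-h$ centered rows.

Expand $\chi(w)$ and its conjugate along the edge and vertex columns. The two expansions must use the same set of rows for these columns, since the special and ordinary parts of a centered row are independent. Hence the two configurations have the same $n_a$, and the signs of the two expansions cancel. Assigning columns to blocks preserves their order, so it creates no further sign.

In block $a$, we choose $n_a-h$ centered rows for the columns $I_a$ and $I'_a$. By Wick's formula, the sum over these choices is
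\[
(W-j-h)_{n_a-h}\,(s_a/W)^{n_a-h}\,x_a^{h-1}\,D_a^h .
\]
The factor $x_a^{h-1}$ accounts for the scaling of row $(a,1)$.

\emph{Step 4: the ordinary entries.} These contribute the permanent of their variance matrix. In block $a$ it has $W-j_a-n_a$ rows and $W-j_a-1$ columns. Suppose that a matching sends $k_{ab}$ rows of block $a$ to columns of block $b$. Counting rows and columns to the left of the edge $e$ gives $k_{e,e+1}-k_{e+1,e}=f_e$. Conversely, this relation and the row counts imply the column counts. Put $k_e=k_{e,e+1}\wedge k_{e+1,e}$. The matchings with given $(k_{ab})$ have total weight
\[
\prod_a(W-j_a-n_a)!\,(W-j_a-1)!\prod_b\frac{(S_{ab}/W)^{k_{ab}}}{k_{ab}!}.
\]
Multiplying all factors and summing over $j$ and $h$, block $a$ contributes $\gamma^{-1}W^{n_a}x_a^{n_a-1}Q_a$. The value $j=W$ gives zero in \eqref{eq:Q}: it forces $n_a=0$, and then $f_{a-1}^-$ or $f_a^+$ is positive. Finally, $\sum_an_a=m$ and $\sum_a(n_a-1)t_a=\sum_ef_e\eta_e$.
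\end{proof}

\subsection{The resolvent}

The same computation describes the resolvent. Let $g\in\C^n$ be supported in the last block, with independent circular Gaussian entries of variance $1/W$ there, and independent of $Y$.

\begin{prop}\label{prop:source}
Let $\psi=(z-Y)^{-1}g$, $t_a=\log|\psi_a|^2$ and $t_{m+1}=0$. Then $(\eta_1,\dots,\eta_m)$ has probability density
\begin{equation}\label{eq:source}
W^me^{-W\mathcal A}\sum_{I}e^{\sum_ef_e\eta_e}\sum_k\prod_{a=1}^mQ_a .
\end{equation}
Here $w=z$ and $I'=I$. The path is extended by a vertex $m+1$, which is the only root, and $m$ owns the edge $m$. In the last block, $s_m=(Sx)_m+1$ and $p_m^+=1/s_m$, while $\Mult_m$ is unchanged.
\end{prop}

\begin{proof}
The map $\psi\mapsto(z-Y)\psi-g$ has exactly one zero, with Jacobian $\chi(z)$. Apply the Kac--Rice formula on $\C^n$, treating $g$ as an additional special column of $Y$ with $x_{m+1}=1$. The determinant $\chi(z)$ omits this column, which amounts to setting $\phi_{m+1}=0$. We then use $d_1,\dots,d_m$ as variables and repeat the proof of Proposition \ref{prop:exact}. All edges have class $\mathsf L$, so equal fluxes force $I=I'$.
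\end{proof}

\section{Asymptotics of the transfer operator}\label{sec:transfer}

\subsection{Definition and limit}

For real $\eta,\eta'$ let $1/y=1-2p+pe^{-\eta}+pe^{\eta'}$, and set
\[
H(\eta,\eta')=u\big(-\log y-p(\eta'-\eta)\big)+r^2\big(y-1-\log y\big).
\]
With $\eta_0=\eta_m=0$ the linear terms telescope, so $\mathcal A=\sum_aH(\eta_{a-1},\eta_a)$.

The \emph{state} $\sigma$ of an edge records its flux and its classes in $I$ and in $I'$. We write $\mathsf{LL}$ for the two states in which both classes are $\mathsf L$, and similarly $\mathsf{RR}$. The set of remaining states is $\mathsf N$, and they all have flux $0$. Introduce rescaled variables by
\[
\eta=\zeta/\sqrt W,\qquad k=\lfloor Wup+\sqrt W\kappa\rfloor,\qquad \omega=(\zeta,\kappa,\sigma).
\]
Then $d\eta\sum_k$ becomes $d\zeta\,d\kappa$. For an interior block whose left and right edges carry $\omega$ and $\omega'$, define
\[
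K(\omega,\omega')=\pm W\,e^{-WH(\eta,\eta')}\,e^{(f\eta+f'\eta')/2}\,|w/z|^{-2Wr^2}\,Q_a .
\]
The sign is negative when exactly one of the two classes in $\sigma'$ is $\mathsf L$. The kernel is zero if the two states are incompatible, or if $k$ or $k'$ is negative. The end blocks give functions $b_-,b_+$ in the same way, with $\sqrt W$ in place of $W$. For this, the edges $0$ and $m$ are treated as having class $\mathsf C$. Proposition \ref{prop:exact} becomes
\begin{equation}\label{eq:transfer}
\int\gamma^me^{-W\mathcal A}\,\E^{z,\eta}|\chi(w)|^2\,d\eta=|w/z|^{2nr^2}\,W\int b_-\,K^{m-2}b_+ .
\end{equation}

The kernel depends on $w$ in two ways, and we treat the corresponding parameters as independent. First, each root of $I$ gives a factor $\delta$, and each root of $I'$ a factor $\bar\delta$. Second, the sum over $j$ is an expectation under the Poisson law of mean $Wr^2$, weighted by $e^{\theta'\iota}$, where
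\[
\iota=\frac{j-Wr^2}{\sqrt W},\qquad \theta'=\sqrt W\log\frac{|w|^2}{r^2}.
\]

Put
\[
\mathsf a=up(1-p)+r^2p^2,\qquad \mathsf b=(u-r^2)p^2 .
\]
Then $\mathsf a>|\mathsf b|$ and $\mathsf a+\mathsf b=up$. Let $\Gamma$ be the centered Gaussian density on $\R^2$ with variances $\mathsf a$ and covariance $-\mathsf b$. Define
\[
\mathcal G(\zeta,\kappa;\zeta',\kappa')=e^{-(\mathsf a\zeta^2+2\mathsf b\zeta\zeta'+\mathsf a\zeta'^2)/2}\,\Gamma(\kappa,\kappa').
\]
For compatible states, let $\mathcal T(\sigma,\sigma')$ be $\pm\det(uC_a+v_av_a^*)_{I_a,I_a'}$ evaluated at $p_a^\pm=p$, with the same sign as in $K$. For incompatible states it is zero.

\begin{lemma}\label{lem:limit}
Let $W\ge W_0$, $|\delta|\le1$ and $|\theta'|\le1$. If the block contains $N\in\{0,1,2\}$ roots of $I$ and $I'$ together, then
\begin{equation}\label{eq:envelope}
|K(\omega,\omega')|\le C|\delta|^Ne^{-c(|\zeta|+|\zeta'|+|\kappa|+|\kappa'|)} .
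\end{equation}
For $\theta'=0$, $K$ converges pointwise to $\mathcal G\otimes\mathcal T$ as $W\to\infty$. Analogous statements hold for $b_\pm$. Write $K=e^{-WH}\mathcal B$ and $\partial=\partial_\eta+\partial_{\eta'}$. Then $e^{-WH}\partial\mathcal B$ also satisfies \eqref{eq:envelope}. It converges to $\mathcal G$ times the derivative at $\eta=\eta'=0$ of
\begin{equation}\label{eq:localT}
\pm e^{(f\eta+f'\eta')/2}\det\big(uC_a/y_a+v_av_a^*\big)_{I_a,I'_a}.
\end{equation}
\end{lemma}

The proof is given in Appendix \ref{app}. All limits also hold when $r$ varies with $W$ and converges, which gives uniformity on $\bulk$. By \eqref{eq:envelope}, the convergence holds in Hilbert--Schmidt norm. This remains true after taking absolute values, or after multiplying by $e^{\theta\zeta}$ with $\theta$ small.

\subsection{The spectral gap}

Let $K_{\mathsf L}$, $K_{\mathsf R}$ and $K_{\mathsf N}$ be the restrictions of $K$ to $\mathsf{LL}$, $\mathsf{RR}$ and $\mathsf N$. The first two involve no root, and they are nonnegative for real $\theta'$. Reflecting the path shows that $K_{\mathsf R}$ is the transpose of $K_{\mathsf L}$, after the change $(\zeta,f)\mapsto(-\zeta,-f)$. We write $e^{\theta\zeta}$ for the multiplication operator, and $|K_{\mathsf N}|$ for the operator whose kernel is the absolute value of that of $K_{\mathsf N}$.

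\begin{prop}\label{prop:gap}
There are $\theta_0,\delta_0>0$ such that the following holds for $W\ge W_0$, $|\theta|,|\theta'|\le\theta_0$ and $|\delta|\le\delta_0$. The operator $K_{\mathsf L}e^{\theta\zeta}$ has a simple eigenvalue $\Lambda(\theta,\theta')$, which is analytic and bounded away from $0$ and $\infty$. Its rank-one spectral projection $\Pi$ is bounded, and for all $k\ge0$,
\[
(K_{\mathsf L}e^{\theta\zeta})^k=\Lambda^k\big(\Pi+O(q^k)\big),\qquad \big\|(|K_{\mathsf N}|e^{\theta\zeta})^k\big\|\le C\,(q|\Lambda|)^k .
\]
The first statement also holds for $K_{\mathsf R}e^{\theta\zeta}$, with eigenvalue $\Lambda(-\theta,\theta')$.
\end{prop}

\begin{proof}
Consider the limit at $\theta=\theta'=\delta=0$. On $\mathsf{LL}$, with rows and columns indexed by the flux, $\mathcal T$ equals
\[
\mathcal T_{\mathsf L}=\begin{pmatrix}\mathsf a&1\\ \mathsf a^2-\mathsf b^2&\mathsf a\end{pmatrix}.
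\]
Its Perron eigenvalue is $\mathsf a+\sqrt{\mathsf a^2-\mathsf b^2}$, which exceeds $|\mathsf b|$. The kernel $\mathcal G\otimes\mathcal T_{\mathsf L}$ is strictly positive and Hilbert--Schmidt. By Jentzsch's theorem, its spectral radius is a simple eigenvalue with strictly positive left and right eigenfunctions. The rest of its spectrum has strictly smaller modulus.

In the absence of roots, the class can change along the path only in the order $\mathsf R\to\mathsf C\to\mathsf L$, and $\mathsf C$ cannot repeat. So the only cycles of $\mathcal T$ within $\mathsf N$ are the loops at the class pairs $(\mathsf R,\mathsf L)$ and $(\mathsf L,\mathsf R)$. These loops have weight $-\mathsf b$. Hence the limit of $|K_{\mathsf N}|$ has a strictly smaller spectral radius than the limit of $K_{\mathsf L}$. The claims follow from Lemma \ref{lem:limit} and analytic perturbation theory \cite{Kato}.
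\end{proof}

\subsection{The top eigenvalue}

Set $\theta'=0$ and write $\Lambda(\theta)=\Lambda(\theta,0)$.

\begin{prop}\label{prop:Lambda}
For $W\ge W_0$ we have $\Lambda(0)=1$. For complex $\tau$ with $|\tau|\le\theta_0\sqrt W$,
\begin{equation}\label{eq:Lambda}
\log\Lambda\big(\tau/\sqrt W\big)=\frac{(1+o(1))\,\tau+(1+o(1))\,\tau^2}{2\xi}+O\big(|\tau|^3W^{-3/2}\big).
\end{equation}
Moreover, the vector $\psi=(z-Y)^{-1}g$ of Proposition \ref{prop:source} satisfies
\begin{equation}\label{eq:green}
\E\big[\,|\psi_1|/|\psi_m|\,\big]\le CWe^{-m/(9\xi)} .
\end{equation}
\end{prop}

\begin{proof}
\emph{Normalization.} Integrating \eqref{eq:source} gives, for every $m\ge2$,
\begin{equation}\label{eq:one}
1=W\int b_-\,K_{\mathsf L}^{m-2}R .
\end{equation}
Here $R$ is the weight of the last block, integrated over $\eta_m$. It does not depend on $m$. It is nonnegative, and positive on any fixed compact set when $W$ is large.

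We claim that $\|R\|_2\le C$. Compared with the block defining $b_+$, the quantity $y_m$ is multiplied by $1-p_m^+$. Dropping the nonnegative second term of $H$, we keep the decay in $\zeta$ given by the first term, and we gain a factor $(1-p_m^+)^{Wu}$. Each minor involves the edge $m$, so it carries a factor $p_m^+$. Since $d\eta_m=dp_m^+/(p_m^+(1-p_m^+))$, the integral over $\eta_m$ is bounded, and the claim follows as in Lemma \ref{lem:limit}.

Let $\alpha,\beta\ge0$ be the left and right eigenfunctions of $K_{\mathsf L}$, with $\int\alpha\beta=1$ and $\|\beta\|_2=1$. They converge in $L^2$ to strictly positive functions. Hence $\int b_-\Pi R>0$ for $W\ge W_0$. Letting $m\to\infty$ in \eqref{eq:one} shows that $\Lambda(0)=1$.

\emph{Variance.} Shift all the variables $\zeta$ by $\theta/(2up)$ in the trace of $(\mathcal Ge^{\theta\zeta})^k$. This shows that $\Lambda(\theta)\to e^{\theta^2/(4up)}$ for real $\theta$. By analyticity, $(\log\Lambda)''(0)\to1/(2up)$. This gives the quadratic term of \eqref{eq:Lambda}.

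\emph{Drift.} Let $\langle\cdot\rangle$ be the expectation under the probability density $\alpha(\omega)K_{\mathsf L}(\omega,\omega')\beta(\omega')$. Its two marginals coincide, and $\Lambda'(0)=\sqrt W\langle\eta\rangle$. By \eqref{eq:envelope}, $\langle|\eta|^3\rangle\le CW^{-3/2}$. Translating $\eta$ and $\eta'$ by the same amount replaces $K_{\mathsf L}$ by a unitarily equivalent operator. The first-order change of the eigenvalue therefore vanishes:
\begin{equation}\label{eq:ward}
W\langle\partial H\rangle=\iint\alpha\,e^{-WH}(\partial\mathcal B)\,\beta .
\end{equation}

On the left side, Taylor's formula gives a constant $c_r$ such that
\[
\partial H=(1-r^2y)\,py\,(e^{\eta'}-e^{-\eta})=up(\eta+\eta')+c_r(\eta'^2-\eta^2)+O(|\eta|^3+|\eta'|^3).
\]
The quadratic term has mean zero. So the left side of \eqref{eq:ward} is $\xi\langle\eta\rangle+O(W^{-1/2})$.

The limit of the right side follows from \eqref{eq:localT}. The Perron vectors of $\mathcal T_{\mathsf L}$ satisfy $\alpha_0\beta_0=\alpha_1\beta_1=1/2$. Differentiating the exponential in \eqref{eq:localT} thus contributes the mean flux, which is $1/2$. Now consider the determinant. The reflection $(\eta,\eta')\mapsto(-\eta',-\eta)$ exchanges its values for $(f,f')=(0,0)$ and $(1,1)$, and preserves its values for $(0,1)$ and $(1,0)$. So its derivatives cancel in the first two cases and vanish in the last two. Hence $\xi\langle\eta\rangle\to1/2$, and \eqref{eq:Lambda} follows.

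\emph{Resolvent.} The expectation in \eqref{eq:green} is obtained by inserting $e^{-\eta_e/2}$ in \eqref{eq:one} on each edge $e<m$. By \eqref{eq:Lambda} with $\tau=-1/2$, each edge contributes $e^{-(1+o(1))/(8\xi)}$.
\end{proof}

\section{Proof of Theorems \ref{thm:density}--\ref{thm:all}: The density and the eigenvectors}\label{sec:vectors}

Under $\E^{z,\eta}$ we have $\chi(z)=0$. Divide \eqref{eq:exact} by $|\delta|^2$ and let $w\to z$. Only the pairs $(I,I')$ with one root each survive. Sorting them by their roots $b$ and $b'$, we get from \eqref{eq:KR} that
\begin{equation}\label{eq:mixture}
\rho_n(z)\,\PP_z(d\eta)=\frac W\pi\sum_{b,b'=1}^m\mm_{b,b'}(d\eta).
\end{equation}
The signed measure $\mm_{b,b'}$ is given by a product of kernels. The edges to the left of both roots are in $\mathsf{LL}$, those between the roots are in $\mathsf N$, and the rest are in $\mathsf{RR}$. Let $d(b,b')$ be the distance from $\{b,b'\}$ to $\{1,m\}$.

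\begin{lemma}\label{lem:pieces}
Let $W\ge W_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The total mass is $\mm_{b,b'}(1)=c_{b'-b}+O(q^{|b-b'|+d(b,b')})$. The numbers $c_j$ do not depend on $m$, satisfy $|c_j|\le Cq^{|j|}$, and converge as $W\to\infty$.
\item For real $\tau$ with $|\tau|\le c\sqrt W$,
\[
|\mm_{b,b'}|\big(e^{\tau(t_a-t_{a'})}\big)\le Cq^{|b-b'|}e^{C(|\tau|+\tau^2)|a-a'|/W}.
\]
\item We have $|\mm_{b,b'}|\big(e^{(t_a-t_b)/2}\big)\le Cq^{|b-b'|}e^{-|a-b|/(9\xi)}$.
\item Let $(\tau_e)$ be bounded, purely imaginary, supported on $O(W)$ edges, and constant on each of a bounded number of intervals. Then, uniformly in $b$ for fixed $b'-b$,
\[
\mm_{b,b'}\big(e^{\sum\tau_e\eta_e}\big)=\mm_{b,b'}(1)\exp\Big(\sum_{e<b}\frac{\tau_e^2+\tau_e}{2\xi}+\sum_{e\ge b}\frac{\tau_e^2-\tau_e}{2\xi}\Big)+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each quantity is a product of a bounded number of powers of $K_{\mathsf L}e^{\theta\zeta}$, $K_{\mathsf N}e^{\theta\zeta}$ and $K_{\mathsf R}e^{\theta\zeta}$, with $\theta=\tau/\sqrt W$. These powers are separated by the root kernels, which are bounded by \eqref{eq:envelope}.

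For (a), replace the powers of $K_{\mathsf L}$ and $K_{\mathsf R}$ by their spectral projections, using $\Lambda(0)=1$. For (b) and (c), take absolute values of the kernels and apply Propositions \ref{prop:gap} and \ref{prop:Lambda}. In (c) we have $\tau=-1/2$ on edges to the left of $b$, or $\tau=1/2$ on edges to the right. In both cases an edge outside $\mathsf N$ contributes $e^{-(1+o(1))/(8\xi)}$.

For (d), note that $(K_{\mathsf L}e^{\theta\zeta})^k/\Lambda(\theta)^k$ is analytic in $\theta$ and bounded uniformly in $k$. By Cauchy's estimate it equals $K_{\mathsf L}^k+O(|\theta|)$. The same holds for $K_{\mathsf R}$, and the boundedly many remaining factors also change by $O(|\theta|)$. Now apply \eqref{eq:Lambda}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}

By \eqref{eq:mixture} and part (a),
\begin{equation}\label{eq:rho}
\pi\rho_n(z)/n=\sum_jc_j+O(1/m).
\end{equation}
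Fix $m$ and let $W\to\infty$. By Lemma \ref{lem:limit}, $\rho_n/n$ converges uniformly on $\bulk$ to a continuous function. For fixed $m$ the matrices satisfy the hypotheses of Theorem \ref{thm:CHNR}, so this function is $1/\pi$. Since $m$ is arbitrary, \eqref{eq:rho} shows that $\sum_jc_j\to1$. We conclude by using \eqref{eq:rho} for large $m$, and the convergence just proved for the finitely many other values. \qed

\medskip
In particular $\rho_n(z)\asymp n$ for $W\ge W_0$. Summing (b) over $b$ and $b'$ then gives
\begin{equation}\label{eq:mgf}
\E_z\,e^{\tau(t_a-t_{a'})}\le Ce^{C(|\tau|+\tau^2)|a-a'|/W},\qquad|\tau|\le c\sqrt W .
\end{equation}
Choosing $\tau=\pm c\sqrt{W/|a-a'|}$, we obtain
\begin{equation}\label{eq:fourth}
\E_z(t_a-t_{a'})^4\le C'\big(|a-a'|/W\big)^2\qquad\text{when }|a-a'|=O(W).
\end{equation}
The same bound holds under each measure $q^{-|b-b'|}|\mm_{b,b'}|$.

\subsection{Proof of Theorem \ref{thm:shape}}

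If $T=0$, then \eqref{eq:fourth} and Kolmogorov's chaining argument give $\E_z\max_a|t_a-t_1|^4\le C(m/W)^2\to0$.

If $0<T<\infty$, then \eqref{eq:fourth} gives tightness. Insert (a) and (d) in \eqref{eq:mixture}. By (b), the terms with large $|b-b'|$ are negligible. Since $\sum_jc_j\to1$, the characteristic function of finitely many increments converges to an average over $U=\lim b/\xi$, which is uniform on $[0,T]$. For given $U$, the limit is the characteristic function of a Brownian motion with drift $1/2$ before $U$ and $-1/2$ after $U$. This proves (2).

If $T=\infty$, let $\nu_n$ be the sum over $b,b'$ of the images of $\mm_{b,b'}/m$ under
\[
\eta\ \longmapsto\ \big(b/m,\ (t_{b+\lfloor\xi v\rfloor}-t_b)_{v\in\R}\big).
\]
Here the profile is extended by constants beyond the ends of the path. The total variations of the signed measures $\nu_n$ are bounded and tight, by (b) and \eqref{eq:fourth}. By (a) and (d), $\nu_n$ converges weakly to the product of the uniform law and the law of $\mathcal Y$.

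It remains to recenter at $J$. By (c), the event $t_{b\pm\lfloor k\xi\rfloor}-t_b>-k/10$ has $|\mm_{b,b'}|$-measure at most $Cq^{|b-b'|}e^{-ck}$. By \eqref{eq:fourth} and chaining, the event that $t$ oscillates by more than $k/10$ on a given stretch of length $\xi$ has measure at most $Cq^{|b-b'|}k^{-4}$. Summing over $k$, we see that $|J-b|/\xi$ is tight under $m^{-1}\sum_{b,b'}|\mm_{b,b'}|$. The maximizer of $\mathcal Y$ is almost surely unique, so (3) follows from the continuous mapping theorem. \qed

\subsection{Proof of Theorem \ref{thm:all}}

If a unit eigenvector has no center, then for every $b$ there is $a$ such that
\[
t_a-t_b>A\log n-|a-b|/(10\xi).
\]
By (c), Markov's inequality and a union bound over $a$, this event has $|\mm_{b,b'}|$-measure at most $Cq^{|b-b'|}Wn^{-A/2}$. By \eqref{eq:mixture}, the expected number of such eigenvalues in $\bulk$ is at most $Cn^{2-A/2}$. This proves (1).

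For (2), fix $\epsilon>0$ and take $\tau=\pm4\epsilon^{-1}\log n$ in \eqref{eq:mgf}. Since $m/W=o(1/\log n)$, we get $\PP_z(|t_a-t_1|>\epsilon)\le n^{-4+o(1)}$. Sum over $a$ and integrate against $\rho_n\le Cn$. \qed

\section{Proof of Theorem \ref{thm:poisson}: Poisson statistics}\label{sec:poisson}

\subsection{A substitute for Minami's estimate}

\begin{prop}\label{prop:minami}
Let $m\ge W\ge W_0$, $z\in\bulk$ and $\epsilon>0$. The $\PP_z$-probability that $Y$ has another eigenvalue within distance $\epsilon$ of $z$ is at most $Cm^2\epsilon^2$.
\end{prop}

\begin{proof}
Let $|w-z|=|\delta|=1/m$, so that $|\theta'|\le C\sqrt W/m$. We first show that
\begin{equation}\label{eq:excursion}
\Big|\int b_-K^{m-2}b_+\Big|\le Cm|\delta|^2\,\Lambda(0,\theta')^m .
\end{equation}
Divide all kernels by $\Lambda(0,\theta')$. Split the sequence of states into stretches in $\mathsf{LL}$, stretches in $\mathsf{RR}$, and the \emph{passages} between consecutive stretches. A passage is either a single block or a run through $\mathsf N$. By Proposition \ref{prop:gap}, each stretch has operator norm at most $C$.

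A class can leave $\mathsf L$, or enter $\mathsf R$, only at a root. So a passage contains at least $N$ roots, where
\[
N=2\ \text{ from }\mathsf{LL}\text{ to }\mathsf{RR},\qquad N=0\ \text{ from }\mathsf{RR}\text{ to }\mathsf{LL},\qquad N=1\ \text{ otherwise}.
\]
Compare the kernels with those at $|\delta|=\delta_0$, and use the bound on $|K_{\mathsf N}|$. This shows that the norms of the passages of a given type, summed over their lengths, total at most $C|\delta|^N$.

Likewise, the initial part of the sequence contributes $C$ if the first stretch is in $\mathsf{LL}$, and $C|\delta|^2$ otherwise. The final part contributes $C$ if the last stretch is in $\mathsf{RR}$, and $C|\delta|^2$ otherwise. The sequences with no stretch contribute $C|\delta|^2$ in total.

A sequence with $k\ge1$ passages therefore carries a factor $C^{k+1}|\delta|^{k+1}$, and a sequence with none carries $C|\delta|^2$. The passages can be placed in at most $m^k/k!$ ways. Since $m|\delta|=1$, summing over $k$ gives \eqref{eq:excursion}.

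By analyticity, $\log\Lambda(0,\theta')=\lambda_1\theta'+O(\theta'^2)$ with $\lambda_1$ real. Also $m\theta'^2\le C$, because $m\ge W$. Put $\nu=nr^2+m\lambda_1\sqrt W$. By \eqref{eq:KR}, \eqref{eq:transfer}, \eqref{eq:excursion} and $\rho_n\ge cn$, the function
\[
F(w)=\frac{\chi(w)}{(w-z)\chi'(z)}\Big(\frac wz\Big)^{-\nu}=1+\sum_{j\ge1}F_j(w-z)^j
\]
satisfies $\E_z|F(w)|^2\le C$ on the circle $|w-z|=1/m$. It is holomorphic on the disk $|w-z|<r$, so Parseval's identity gives $\E_z\sum_j|F_j|^2m^{-2j}\le C$.

We may assume that $\epsilon\le1/(2m)$. If $F$ has a zero within distance $\epsilon$ of $z$, the Cauchy--Schwarz inequality gives
\[
1\le2m^2\epsilon^2\sum_{j\ge1}|F_j|^2m^{-2j}.
\]
Markov's inequality completes the proof.
\end{proof}

\subsection{Cutting the band}

For each $a$, let $Z_a^-$ and $Z_a^+$ be $W\times W$ Gaussian matrices with entries of variance $p/W$, independent of each other and of $Y$. Given $a<a'$, take the principal submatrix of $Y$ on the blocks $a,\dots,a'$. Add $Z_a^-$ to its first diagonal block if $a>1$, and $Z_{a'}^+$ to its last diagonal block if $a'<m$. The resulting matrix $Y^{[a,a']}$ has the law of Definition \ref{def:model}. Disjoint intervals give independent matrices. Write $\chi^{[a,a']}$ for the characteristic polynomial.

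\begin{lemma}\label{lem:cut}
For every $D>0$ there is $A$ such that the following holds for $W\ge W_0$. If $1<a<a'<a''\le m$, $a'-a\ge AW\log n$ and $w\in\bulk$, then with probability at least $1-n^{-D}$,
\[
\left|\log\left|\frac{\chi^{[1,a'']}(w)\,\chi^{[a,a']}(w)}{\chi^{[1,a']}(w)\,\chi^{[a,a'']}(w)}\right|\right|\le n^{-D}.
\]
\end{lemma}

\begin{proof}
Let $M=w-Y^{[a,a']}$ and $G=M^{-1}$. Eliminate the blocks to the left of $a$ by a Schur complement. This replaces $M$ by $M+\Delta$, where $\Delta$ is supported on the diagonal block $a$:
\[
\Delta=Z_a^--Y_{a,a-1}\,G^-_{a-1,a-1}\,Y_{a-1,a}.
\]
Here $G^-$ is the resolvent of the eliminated principal submatrix. Eliminating the blocks to the right of $a'$ gives a similar matrix $\Delta'$, supported on block $a'$. The ratio in the statement equals
\[
\frac{\det(M+\Delta+\Delta')\det M}{\det(M+\Delta)\det(M+\Delta')}=\det\big(1-\Theta\,G_{aa'}\,\Theta'\,G_{a'a}\big).
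\]
In this formula $\Theta=\Delta-\Delta\,[(M+\Delta)^{-1}]_{aa}\,\Delta$, and $\Theta'$ is defined in the same way from $\Delta'$.

Each diagonal resolvent block that occurs here, as well as $G_{aa}$ and $G_{a'a'}$, is the inverse of the sum of two independent $W\times W$ matrices. One of them has i.i.d.\ Gaussian entries of variance at least $(1-2p)/W$. By considering the distance from each row to the span of the others, such an inverse has norm greater than $s$ with probability at most $CW^3/s^2$. So there is $A'=A'(D)$ such that $\Theta$, $\Theta'$, $G_{aa}$ and $G_{a'a'}$ have norm at most $n^{A'}$, except with probability $n^{-D}/2$.

Apply \eqref{eq:green} to $Y^{[a,a']}$. It gives
\[
\E\big[\,|G_{aa'}g|/|G_{a'a'}g|\,\big]\le CWn^{-cA}.
\]
Since $g$ is an independent Gaussian vector, $\PP\big(|G_{aa'}g|\le s\|G_{aa'}\|\big)\le Ws^2$. Taking $A$ large therefore makes $\|G_{aa'}\|$ smaller than any prescribed power of $1/n$, with the required probability. The same holds for $G_{a'a}$ by reflection.
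\end{proof}

\subsection{Conclusion of the proof}

Choose $\varepsilon$ so that $z$ is in the interior of $\bulk$. Fix a large constant $D$, let $A$ be as in Lemma \ref{lem:cut}, and put $\ell=\lceil AW\log n\rceil+1$. By hypothesis we can choose $m_0$ with $\ell\ll m_0\ll\sqrt n$. Note that $m_0\ll m$.

Partition $\{1,\dots,m\}$ into \emph{long} intervals with lengths between $m_0$ and $2m_0$. Cover each junction by a \emph{bridge}, which overlaps each of the two adjacent long intervals in $\ell$ blocks. Define
\[
\mathcal E(w)=\log|\chi(w)|-\sum_{\text{long}}\log|\chi^{\mathcal I}(w)|-\sum_{\text{bridges}}\log|\chi^{\mathcal I}(w)|+\sum_{\text{overlaps}}\log|\chi^{\mathcal I}(w)| .
\]
Apply Lemma \ref{lem:cut} successively from left to right. For each $w\in\bulk$, we get $|\mathcal E(w)|\le n^{1-D}$ with probability at least $1-n^{1-D}$.

With probability tending to one, all the matrices involved have norm at most $n$. On that event $\|\mathcal E\|_{L^2(\bulk)}\le n^3$. Let $\varphi\ge0$ be smooth with compact support, and put $\varphi_n(w)=\varphi(\sqrt n(w-z))$. The set of $w\in\bulk$ where $|\mathcal E(w)|>n^{1-D}$ has expected area at most $\pi n^{1-D}$. For large $D$, the Cauchy--Schwarz inequality therefore gives
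\[
\int\mathcal E\,\nabla^2\varphi_n\,dw\ \longrightarrow\ 0\qquad\text{in probability}.
\]
So, up to an error that tends to zero, $\sum_\lambda\varphi_n(\lambda)$ is the signed sum of the same linear statistics for the long intervals, the bridges and the overlaps.

By Theorem \ref{thm:density}, the total contribution of the bridges and the overlaps has expectation $O(\ell/m_0)\to0$. The long intervals give independent point processes in the variable $\sqrt n(\lambda-z)$. On a compact set, each has intensity $O(m_0/m)\to0$, and their intensities add up to $1/\pi+o(1)$. By Proposition \ref{prop:minami}, the expected number of these processes with two or more points in the compact set is $O(m_0^2/n)\to0$. The Poisson limit theorem for null arrays of point processes \cite{Kal} shows that their sum converges to the Poisson process of intensity $1/\pi$. Hence $\sum_\lambda\varphi_n(\lambda)$ has the required limit in law for every such $\varphi$, which proves the theorem. \qed

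\appendix
\section{Remaining proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
\emph{The action.} The function $-\log y-p(\eta'-\eta)$ is convex. It vanishes at the origin together with its gradient, and its Hessian there is positive definite. The second term of $H$ is nonnegative. Hence
\[
H\ge c\big(\eta^2\wedge|\eta|+\eta'^2\wedge|\eta'|\big),\qquad\text{and so}\qquad WH\ge c(|\zeta|+|\zeta'|)-C .
\]
Taylor's formula gives $WH\to(\mathsf a\zeta^2+2\mathsf b\zeta\zeta'+\mathsf a\zeta'^2)/2$.

\emph{The discrete variables.} Let $P(j,k,k')$ be the Poisson probability of $j$, with mean $Wr^2$, multiplied by the multinomial probability in \eqref{eq:Q}. By Stirling's formula, $P$ equals a prefactor times $\exp\big(-W\mathcal J(j/W,k/W,k'/W)\big)$. The rate function $\mathcal J$ is continuous on the compact simplex. It vanishes only at the interior point $(r^2,up,up)$, where its Hessian is positive definite. The prefactor is $O(W^{-3/2})$ near this point, and at most polynomial in $W$ elsewhere. The bounded shifts by $n_a$ and $f^\pm$ affect only the constants. Therefore
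\[
W^{3/2}P\le Ce^{-c(\iota^2+\kappa^2+\kappa'^2)},
\]
and $W^{3/2}P$ converges to a Gaussian density in $(\iota,\kappa,\kappa')$.

The sum over $j$, divided by $\sqrt W$, is a Riemann sum in $\iota$. The bound above dominates the weight $e^{\theta'\iota}$. Conditioning on $j$, we find that the limiting variance of $\kappa$ and of $\kappa'$ is $up(1-p)+r^2p^2=\mathsf a$. Their covariance is $-up^2+r^2p^2=-\mathsf b$. This produces the density $\Gamma$.

\emph{The other factors.} For bounded $\iota$ we have $(W-j-h)_{n_a-h}/W^{n_a-h}\to u^{n_a-h}$, and this ratio is always bounded. Moreover,
\[
\sum_h(u/y_a)^{n_a-h}D_a^h=\det\big(uC_a/y_a+v_av_a^*\big)_{I_a,I_a'} .
\]
The factors that depend on $(\eta,\eta')$ are smooth. They and their derivatives are bounded by $C|\delta|^Ne^{C(|\eta|+|\eta'|)}$, and the exponential is absorbed by $e^{-WH}$ for $W\ge W_0$. Dominated convergence now gives the claims about $K$ and $\partial\mathcal B$. An end block has only one variable $\kappa$, which accounts for the factor $\sqrt W$ in $b_\pm$.
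\end{proof}

\end{document}
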